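\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\renewcommand{\P}{\mathcal{P}}

\begin{document}
\title{A short proof that bias implies low rank over all prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A polynomial over a finite field is biased when its values are far from equidistributed, and it has low rank when it is determined by a few polynomials of smaller degree. Bhowmick and Lovett, building on Green and Tao and on Kaufman and Lovett, proved that a degree $d$ polynomial over $\F_p$ with bias at least $p^{-s}$ has rank bounded in terms of $d$ and $s$ alone.

We give a short, self-contained proof that treats all primes at once, including $p\le d$. It needs no regularity lemma, tensor rank or algebraic geometry. The key lemma says that the average of a polynomial phase over \emph{every} coset of a random subspace of small dimension is close to its global average. It follows from the triangle and Cauchy--Schwarz inequalities. The proof shows that the polynomial is a function of $(2^{d+1}(s+2))^{d-1}$ of its own derivatives.
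\end{abstract}

\section{Introduction}

The bias of a polynomial $f:\F^n\to\F$ over a finite field measures how far the values of $f$ are from uniform. Its rank is the least number of polynomials of smaller degree whose values determine that of $f$. A basic principle of higher order Fourier analysis is that large bias forces small rank. Over a fixed prime field this is due to Green and Tao~\cite{GT09} for degrees below the characteristic, and to Kaufman and Lovett~\cite{KL08} for all degrees. Bhowmick and Lovett~\cite{BL15} made the bound independent of the field. These proofs regularize a system of polynomials and then study its distribution on parallelepipeds, which leads to Ackermann-type bounds. Here we show that both steps can be dropped.

Write $\P_d(\F^n)$ for the functions $\F^n\to\F$ given by polynomials of total degree at most $d$, and write $D_hf(x)=f(x+h)-f(x)$. For $\F=\F_p$, put $e(a)=\exp(2\pi i a/p)$. The following is the main theorem of~\cite{BL15}, with an explicit value of $c$.

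\begin{thm}\label{thm:main}
Given $d,s\in\N$, set $c=(2^{d+1}(s+2))^{d-1}$. If $\F$ is any prime field and $f\in\P_d(\F^n)$ satisfies $|\E_{x\in\F^n}[e(f(x))]|\ge|\F|^{-s}$, then
$$
f(x)=\Gamma(g_1(x),\ldots,g_c(x))\qquad\text{for all }x\in\F^n,
$$
for some function $\Gamma:\F^c\to\F$ and some derivatives $g_i=D_{h_i}f\in\P_{d-1}(\F^n)$.
\end{thm}

Bhowmick and Lovett go on to control the degree of $\Gamma$, after regularizing the $g_i$, and to list decode Reed--Muller codes. Those are separate deductions from the theorem, and we do not revisit them.

\subsection{Non-prime fields}

The paper~\cite{BL15} also has a version of the theorem for arbitrary finite fields of characteristic greater than $d$. Our key lemma holds over every finite field, and we recover that version, again with a bound polynomial in $s$, as Theorem~\ref{thm:nonprime}.

\subsection{Proof overview}

Let $F=e(f)$, let $\mu$ be its mean, and let $F_H(x)$ be its average over the coset $x+H$ of a subspace $H$. Then
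$$
F_H(x)=e(f(x))\cdot\E_{h\in H}[e(D_hf(x))].
$$
So at any point where $F_H(x)$ is very close to $\mu\neq0$, the value $f(x)$ can be read off from the derivatives of $f$ along $H$. For a random $H$ of small dimension, a variance computation shows that most points are of this kind. The hard part of~\cite{GT09,KL08,BL15} is to deal with the exceptional points.

We show that there are no exceptional points: $F_H$ is close to $\mu$ everywhere. The reason is that $|F_U-\mu|^2$, for any subspace $U$, is a signed sum of four averages of phases of degree at most $d-1$. By induction, averaging it along a further random subspace makes it \emph{uniformly} close to its mean. That mean is the variance, which is small when $U$ is random.

\subsection{Related work}

Recovering $f$ from an average of its derivatives is an idea of Bogdanov and Viola~\cite{BV10}. Sampling the directions from a random subspace, the variance computation, and the observation that few derivatives span all those along the subspace are from~\cite[Section~3]{BL15}.

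The closest relative of our induction is Viola's proof~\cite{Vio09} that a sum of $d$ small-bias generators fools polynomials of degree $d$. It too combines the Bogdanov--Viola identity with Cauchy--Schwarz, and loses a square root for each degree. A small-bias set spans the whole space, so it gives no bound on the rank. Our contribution is to run such an induction for random subspaces of bounded dimension, with the maximum over cosets \emph{inside} the expectation, and to observe that this yields exact computation. Asking for uniformity in the base point is in the spirit of Furstenberg's proof of Weyl's theorem through unique ergodicity~\cite{Fur61}.

A second route to the rank bound compares the analytic rank and the partition rank of tensors. Janzer~\cite{Jan20} and Mili\'cevi\'c~\cite{Mil19} obtained polynomial bounds, Cohen and Moshkovitz~\cite{CM23} a linear bound over large fields, and Moshkovitz and Zhu~\cite{MZ22} a quasi-linear bound over all finite fields. Chen and Ye~\cite{CY26} recently obtained a linear bound over all finite fields. For $p>d$ these results give more than we do: they express $f$ as a short sum of products, up to terms of lower degree, and \cite{CY26} gives rank $O_d(s)$. Their proofs are considerably longer. They also do not cover $p\le d$, since passing from the tensor back to $f$ requires division by $d!$. In that range we know of no earlier bound that is polynomial in $s$ for general $d$. See~\cite{HS10} for degrees three and four, and \cite[Section~3.4]{KS26} for a recent account over $\F_2$.

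None of these results is used below.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation. The key lemma is proved in Section~\ref{sec:cosets}. Section~\ref{sec:exact} deduces Theorem~\ref{thm:main} and then treats non-prime fields.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\F$ is a finite field of size $q$ and characteristic $p$, and $V=\F^n$. We fix a nontrivial additive character $\chi$ of $\F$; its values are $p$-th roots of unity. Averages over finite sets are uniform. If $f\in\P_d(V)$ with $d\ge1$, then $D_hf\in\P_{d-1}(V)$ for every $h$.

For $F:V\to\C$ and a subspace $H\subseteq V$, let
$$
F_H(x)=\E_{h\in H}[F(x+h)].
$$
Thus $F_V$ is the constant $\E F$, and $(F_U)_W=F_{U+W}$. We write $\|F\|_\infty=\max_{x\in V}|F(x)|$.

Let $\cH_k$ be the distribution of the span of $k$ vectors $z_1,\ldots,z_k\in V$ chosen uniformly and independently. For $a\in\F^k$, write $a\cdot z=\sum_i a_iz_i$. For any fixed $z$ and uniform $a$, the vector $a\cdot z$ is uniform on the span of the $z_i$. If $U\sim\cH_j$ and $W\sim\cH_k$ are independent, then $U+W\sim\cH_{j+k}$.

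The quantity we study is
$$
N_k(F)=\E_{H\sim\cH_k}\,\|F_H-\E F\|_\infty .
$$
The map $F\mapsto F_H-\E F$ is linear for each $H$. Hence $N_k$ is a seminorm, and it vanishes on constants.

\section{Every coset of a random subspace sees the bias}\label{sec:cosets}

\begin{lemma}\label{lem:key}
For integers $d\ge0$ and $t\ge1$, let $k=k(d,t)=(2^{d+1}-2)t$. Then every $f\in\P_d(V)$ satisfies
$$
N_k(\chi(f))<4q^{-t}.
$$
\end{lemma}

We first record the variance computation, which has nothing to do with polynomials.

\begin{claim}\label{claim:var}
If $F:V\to\C$ has $\|F\|_\infty\le1$, then $\E_{U\sim\cH_j}\E_{x\in V}|F_U(x)-\E F|^2\le q^{-j}$.
\end{claim}

\begin{proof}
Choose $x,z_1,\ldots,z_j\in V$ uniformly and independently, and let $U$ be the span of the $z_i$. The points $x+a\cdot z$, for $a\in\F^j$, are uniform and pairwise independent: for $a\ne b$ the difference $(a-b)\cdot z$ is uniform, and $x+a\cdot z$ is uniform given $z$. So $F_U(x)$ is an average of $q^j$ pairwise independent random variables, each of mean $\E F$ and variance at most $1$.
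\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We use induction on $d$, for all $t$ at once. Let $F=\chi(f)$ and $\mu=\E F$. If $d=0$, then $F$ is constant and $N_k(F)=0$. Let $d\ge1$ and $k'=k(d-1,2t)$, so that $k=2t+k'$.

For any two subspaces $A,B\subseteq V$,
$$
F_A(x)\overline{F_B(x)}=\E_{a\in A,\,b\in B}\big[\chi(f(x+a)-f(x+b))\big].
$$
For fixed $a,b$, the polynomial $f(x+a)-f(x+b)=D_af(x)-D_bf(x)$ lies in $\P_{d-1}(V)$. The induction hypothesis and the triangle inequality for $N_{k'}$ therefore give
\begin{equation}\label{eq:product}
N_{k'}\big(F_A\overline{F_B}\big)<4q^{-2t}.
\end{equation}

Fix a subspace $U$. Since $\mu=F_V$, we can expand
$$
G:=|F_U-\mu|^2=F_U\overline{F_U}-F_U\overline{F_V}-F_V\overline{F_U}+|\mu|^2 ,
$$
and \eqref{eq:product} yields $N_{k'}(G)<12q^{-2t}$. For every subspace $W$ and every $x\in V$, Cauchy--Schwarz gives
$$
|F_{U+W}(x)-\mu|^2=\big|\E_{w\in W}[F_U(x+w)-\mu]\big|^2\le G_W(x)\le\E G+\|G_W-\E G\|_\infty .
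$$
Taking the maximum over $x$ and then averaging over $W\sim\cH_{k'}$, we get
$$
\E_{W\sim\cH_{k'}}\|F_{U+W}-\mu\|_\infty^2\le\E_{x\in V}|F_U(x)-\mu|^2+12q^{-2t}.
$$

Now average over $U\sim\cH_{2t}$. By Claim~\ref{claim:var}, the first term on the right averages to at most $q^{-2t}$. As $U+W\sim\cH_k$, we conclude that
\[
N_k(F)^2\le\E_{H\sim\cH_k}\|F_H-\mu\|_\infty^2\le13q^{-2t}<(4q^{-t})^2.\qedhere
\]
\end{proof}

\section{Bias implies exact computation by few derivatives}\label{sec:exact}

Two observations turn Lemma~\ref{lem:key} into a rank bound. Both hold over any finite field. The first says that the derivatives along a good subspace determine $\chi(f)$.

\begin{claim}\label{claim:decode}
Let $F=\chi(f)$ have mean $\mu$, where $|\mu|\ge q^{-s}$, and let $H$ be a subspace with $\|F_H-\mu\|_\infty<4q^{-s-2}$. If $D_hf(x)=D_hf(y)$ for all $h\in H$, then $\chi(f(x))=\chi(f(y))$.
\end{claim}

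\begin{proof}
Let $\zeta=\chi(f(x)-f(y))$. By assumption $f(x+h)-f(y+h)=f(x)-f(y)$ for all $h\in H$, so $F_H(x)=\zeta F_H(y)$. Hence
$$
q^{-s}|1-\zeta|\le|\mu-\zeta\mu|\le|\mu-F_H(x)|+|F_H(y)-\mu|<8q^{-s-2},
$$
and so $|1-\zeta|<8/q^2\le4/p$. A $p$-th root of unity other than $1$ is at distance at least $2\sin(\pi/p)\ge4/p$ from $1$. Therefore $\zeta=1$.
\end{proof}

The second says that a few of these derivatives determine the rest.

\begin{claim}\label{claim:span}
Let $f\in\P_d(V)$ with $d\ge1$, and let $H$ be the span of $z_1,\ldots,z_k$. Then the functions $D_hf$, for $h\in H$, span an $\F$-vector space of dimension at most $(k+1)^{d-1}$.
\end{claim}

\begin{proof}
Expand $f(x+a\cdot z)-f(x)$ as a polynomial in $a=(a_1,\ldots,a_k)$:
$$
D_{a\cdot z}f(x)=\sum_{1\le|\alpha|\le d}a^\alpha f_\alpha(x),\qquad f_\alpha\in\P_{d-|\alpha|}(V).
$$
The $f_\alpha$ with $|\alpha|=d$ are constants. So each $D_hf$ is a linear combination of $1$ and the $f_\alpha$ with $1\le|\alpha|\le d-1$. The number of these is $\binom{k+d-1}{d-1}\le(k+1)^{d-1}$.
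\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Take $\chi=e$, $F=e(f)$ and $k=k(d,s+2)$, so that $k+1\le2^{d+1}(s+2)$. By Lemma~\ref{lem:key}, some subspace $H$ spanned by $k$ vectors satisfies $\|F_H-\E F\|_\infty<4q^{-s-2}$. By Claim~\ref{claim:span}, there are $h_1,\ldots,h_c\in H$, not necessarily distinct, such that the polynomials $g_i=D_{h_i}f$ span all $D_hf$ with $h\in H$.

Suppose that $g_i(x)=g_i(y)$ for all $i$. Then $D_hf(x)=D_hf(y)$ for all $h\in H$, and Claim~\ref{claim:decode} gives $e(f(x))=e(f(y))$. Since $\F$ is a prime field, $e$ is injective, so $f(x)=f(y)$. Thus $f(x)$ is a function of $(g_1(x),\ldots,g_c(x))$.
\end{proof}

\subsection{Extension to non-prime fields}

Over a non-prime field $\chi$ is not injective, so we need to work with all characters at once. As in~\cite{BL15}, we pass to the multilinear form attached to $f$, which has the same bias for every nontrivial character.

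\begin{thm}\label{thm:nonprime}
Let $d,s\in\N$, and let $\F$ be a finite field of size $q$ and characteristic $p>d$. If $f\in\P_d(\F^n)$ satisfies $|\E_x[\chi(f(x))]|\ge q^{-s}$, then $f$ is a function of at most $(2^{d+1}(2^ds+3))^{d-1}+1$ polynomials in $\P_{d-1}(\F^n)$.
\end{thm}

\begin{proof}
Let $f_d$ be the homogeneous part of $f$ of degree $d$, and let $T(y_1,\ldots,y_d)=D_{y_1}\cdots D_{y_d}f$. Checking on monomials shows that $T$ does not depend on $x$, that it is $\F$-linear in each $y_i$, and that $T(x,\ldots,x)=d!\,f_d(x)$.

Put $b_j=\E_{x,y_1,\ldots,y_j}[\chi(D_{y_1}\cdots D_{y_j}f(x))]$. Then
$$
b_{j+1}=\E_{y_1,\ldots,y_j}\big|\E_x[\chi(D_{y_1}\cdots D_{y_j}f(x))]\big|^2\ge|b_j|^2 .
$$
Hence $\E[\chi(T)]=b_d\ge q^{-r}$, where $r=2^ds$. Rescaling $y_1$ shows that $\chi(\lambda T)$ has this same mean for every nonzero $\lambda\in\F$.

Apply Lemma~\ref{lem:key} on the space $V^d$ with $k=k(d,r+3)$ to each $\lambda T$, and sum over $\lambda\ne0$. This gives
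$$
\E_{H\sim\cH_k}\sum_{\lambda\ne0}\big\|\chi(\lambda T)_H-b_d\big\|_\infty<4q^{-r-2}.
$$
So a single subspace $H\subseteq V^d$, spanned by $k$ vectors, meets the hypothesis of Claim~\ref{claim:decode} for all the $\lambda T$, with $r$ in place of $s$. The values $D_hT(y)$, for $h\in H$, therefore determine $\chi(\lambda T(y))$ for every $\lambda$, and hence determine $T(y)$. By Claim~\ref{claim:span}, $T$ is a function of $(k+1)^{d-1}\le(2^{d+1}(r+3))^{d-1}$ polynomials in $\P_{d-1}(V^d)$.

Since $p>d$, we may write $f(x)=T(x,\ldots,x)/d!+(f-f_d)(x)$. Restricting those polynomials to the diagonal and adding $f-f_d$ to the list completes the proof.
\end{proof}

\end{document}
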